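\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{tm}{Theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hodge}{\mathbb{E}}
\newcommand{\PE}{\mathbf{P}\mathbb{E}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\C}{\mathsf{C}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\wV}{\widehat{V}}
\newcommand{\ta}{\tilde{\alpha}}
\newcommand{\tb}{\tilde{\beta}}
\newcommand{\bpf}{\noindent {\em Proof.} }
\newcommand{\epf}{\qed \vspace{+10pt}}

\begin{document}
\title{Hodge integrals and strata of differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

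\pagestyle{plain}
\setcounter{section}{-1}
\section{\bf{Introduction}}

Let $\hodge$ be the Hodge bundle over the moduli stack $\Mb_{g,n}$ of
stable curves, with $g,n\geq 1$. Write $\lambda_j$ for its Chern classes and
$\psi_i$ for the cotangent line classes. The main theorem of Faber and
Pandharipande in [FP] is the evaluation
\begin{equation}\label{fp}
1+\sum_{g\geq 1}\sum_{i=0}^g t^{2g}k^i\int_{\Mb_{g,1}}\psi_1^{2g-2+i}\lambda_{g-i}
=\Big(\frac{t/2}{\sin(t/2)}\Big)^{k+1}.
\end{equation}
These integrals are intersection numbers on the space $\PE$ of stable
differentials up to scale. Indeed, if $\xi=c_1(\oh_{\PE}(1))$, then
$(1-\xi)^{-1}$ pushes forward to $c(\hodge)^{-1}$, which equals
$1-\lambda_1+\lambda_2-\cdots$ by [Mu]. The space $\PE$ is stratified by the
orders of the zeros. We extend (\ref{fp}) here to every stratum and to
any number of cotangent lines.

Let $a=(a_1,\ldots,a_n)$ be positive integers for which
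$$r=2g-2-\sum_{i=1}^n(a_i-1)\ \geq\ 0.$$
The stratum $\Hb_g(a)\subset\PE$ is the closure of the locus of
differentials on nonsingular curves with order $a_i-1$ at the $i^{th}$
marking and with $r$ further simple zeros. Its Hodge integrals are the
coefficients of the polynomial
$$I_g(a)=\int_{\Hb_g(a)}\frac{1}{(1-\xi)\prod_{i=1}^n(1-d_i\psi_i)}
\ \in\Q[d_1,\ldots,d_n].$$
Set $\cS(z)=\frac{\sinh(z/2)}{z/2}$, and let $[z^m]$ denote the coefficient
of $z^m$. As $\Hb_g(1)=\PE$, formula (\ref{fp}) is equivalent to
\begin{equation}\label{fpp}
I_g(1)=d^{2g-2}\,[z^{2g}]\,\cS(z)^{d-1},\qquad d=d_1=-k.
\end{equation}

Three parts of $I_g(a)$ have been studied closely. First, $I_g(1,\ldots,1)$
is the series of linear Hodge integrals of [ELSV] and [OP1]. Subsequent work
in this case has added more Hodge classes: see [LLZ], [OP2] for the
Mari\~no-Vafa formula and [GPS] for conjectures with five classes. Second,
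if $r=0$, the integral of $\xi^{2g-1}\psi_2\cdots\psi_n$ is the Masur-Veech
volume up to a simple factor. It was determined by Sauvaget [S2] for $n=1$
and by Chen, M\"oller, Sauvaget, and Zagier [CMSZ] for all $n$. Third, if
$r=0$, the integral of the top power of $\psi_1$ was found by Costantini,
Sauvaget, and Schmitt [CSS]. Any single coefficient of $I_g(a)$ can be
calculated by the algorithms of [S1] and [CMZ]. We know of no earlier closed
formula for general strata which covers all powers of $\xi$.

The answer is expressed by Stirling's expansion of a ratio of Gamma
functions:
$$G_d(u)=\left(\frac{\Gamma(u+\frac{1+d}2)}{\Gamma(u+\frac{1-d}2)}\right)^{1/d}
=u\,\exp\Big(-\sum_{m\geq1}\frac{B_{2m+1}(\frac{1+d}2)}{d\,m(2m+1)}\,u^{-2m}\Big).$$
Here $B_m(x)$ is the Bernoulli polynomial. We regard
$G_d=u+\frac{1-d^2}{24}u^{-1}+\cdots$ as a formal series with coefficients in
$\Q[d^2]$. For $c\geq1$, let $Q_c(u)$ be the sum of the terms of positive
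degree in $G_0(u)^c/c$. Let
$$\Delta f(u)=f(u+d/2)-f(u-d/2).$$

\begin{tm}\label{one}
If $d_1=d$ and $d_2=\cdots=d_n=0$, then
$$I_g(a)=d^r\sum_{s=0}^r\frac{(-1)^{s+1}}{s!\,(r-s)!}\cdot
\frac{[u^{-1}]\ u^{r-s}\,G_d(u)^{a_1+s}\prod_{i=2}^n\Delta Q_{a_i}(u)}
{(a_1+s)(a_1+s+d)}.$$
\end{tm}

\noindent
The case $a=(1)$ is (\ref{fpp}), as we check in Section 3.4. At the other
extreme, the minimal stratum gives
$$I_g(2g-1)=-\frac{[u^{-1}]\,G_d(u)^{2g-1}}{(2g-1)(2g-1+d)}.$$
The constant term is the volume formula of [S2], and the leading term is the
integral of [CSS]. For example, $I_2(3)=(d^2-1)(d-3)/1920$.

Our main result allows all the cotangent lines at once. Let $x_i=a_i/d_i$.
For $i<j$, let
$$k_{ij}(y)=\frac{4y^2-(d_i-d_j)^2}{4y^2-(d_i+d_j)^2},\qquad
K_{ij}=k_{ij}(u_j-u_i),$$
where $K_{ij}$ is expanded in powers of $u_j^{-1}$. A map
$\tau:\{1,\ldots,n-1\}\to\{2,\ldots,n\}$ with $\tau(i)>i$ defines a tree
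with root $n$. Write $j\preceq i$ if $\tau^m(j)=i$ for some $m\geq0$. Summing
over these $(n-1)!$ trees, define
$$\Omega=\sum_\tau\ \prod_{i=1}^{n-1}x_{\tau(i)}
\Big(\prod_{j\preceq i}K_{j\,\tau(i)}-1\Big).$$

\begin{tm}\label{main}
If $r=0$, then
$$I_g(a)=\frac{-1}{\prod_i a_id_i}\ \Sym\
\frac{[u_1^{-1}]\cdots[u_n^{-1}]\ \ \Omega\cdot\prod_{i=1}^nG_{d_i}(u_i)^{a_i}}
{(1+x_1)(x_2-x_1)\cdots(x_n-x_{n-1})}.$$
The coefficient of $u_n^{-1}$ is taken first, and $\Sym$ is the sum over the
$n!$ permutations of the pairs $(a_i,d_i)$.
\end{tm}

\noindent
The case $r>0$ is an explicit finite sum of such expressions, by
Lemma \ref{forget}. Hence one formula contains all linear Hodge integrals and
all Masur-Veech volumes of holomorphic differentials.

The strata are not always connected. If $r=0$ and every $a_i$ is odd, half of
the divisor of the differential is a theta characteristic. Let $I_g^\pm(a)$ be
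the contribution to $I_g(a)$ of the even locus minus that of the odd locus.

\begin{tm}\label{spin}
The polynomial $2^{g+n-1}I^\pm_g(a)$ is given by the formula of
Theorem \ref{main} after the substitutions
\begin{align*}
K_{ij}&\ \mapsto\ k_{ij}(u_j-u_i)\,k_{ij}(u_j+u_i),\\
G_{d_i}(u_i)^{a_i}&\ \mapsto\ \frac{u_i}{\sqrt{u_i^2-d_i^2/4}}\,
\Big(G_{d_i}(u_i-\tfrac12)\,G_{d_i}(u_i+\tfrac12)\Big)^{a_i/2}.
\end{align*}
\end{tm}

\noindent
For the signed volumes, see [CMSZ] and [BPV]. Finally, let
$Y_g\subset\Hb_g(2g-1)$ and $Y'_g\subset\Hb_g(g,g)$ be the hyperelliptic
components.

\begin{tm}\label{hyp}
For $g\geq1$,
\begin{align*}
\int_{Y_g}\frac1{(1-\xi)(1-d\psi_1)}
&=\frac{\prod_{j=1}^g\big(d^2-(2j-1)^2\big)}{4^g\,(2g+1)!\,(d+2g-1)},\\
\int_{Y'_g}\frac1{(1-\xi)(1-d\psi_1)}
&=\frac{d\,\prod_{j=1}^g(d^2-j^2)}{(2g+2)!\,(d+g)}.
\end{align*}
In integrals over $Y'_g$, the class $\psi_2$ may be replaced by $\psi_1$.
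\end{tm}

\noindent
Kontsevich and Zorich [KZ] showed that the components of the strata with
$r=0$ and all $a_i\geq2$ are distinguished by parity and hyperellipticity.
Theorems 2--4 therefore evaluate every monomial in $\xi,\psi_1,\ldots,\psi_n$
on each of their components. Meromorphic strata and products of several Hodge
classes are not covered by these theorems.

The proof has two steps. In Section 1, the integrals with a single cotangent
line over strata with residue conditions are assembled into vector fields on
a space of power series. The divisor relations of [S1] and [CMZ] express
$I_g(a)$ through products of these vector fields. The resulting sum over
orderings is modeled on the formula of [BSSZ] for double ramification cycles.
In Section 2, we show that imposing one residue condition gives a second
order equation for each vector field. After a Legendre transformation, this
equation is solved by a vertex operator, with initial conditions supplied by
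[CSS]. The series $G_0$ and its inverse already govern the volumes in [CMSZ].
A link between residue conditions and the KP hierarchy, where such vertex
operators arise, was found in [BRZ].

\section{\bf{Reconstruction from one cotangent line}}

\subsection{Strata with residue conditions}
A {\em type} $B$ is a finite set of components $v$, each with a genus $g_v$,
a set of zeros, and a set of poles, together with a partition of all the poles
into nonempty {\em groups}. Each zero and pole has a positive integer
{\em index}. A zero of index $a$ has order $a-1\geq0$, and a pole of index $b$
has order $b+1\geq2$. Every component must be stable, with divisor of degree
$2g_v-2$. It follows that the number $n_v$ of zeros on $v$ is positive.

Consider the differentials of this type which are nonzero on each component
and have residue sum $0$ in each group, modulo a common scalar. We write $B$
also for the compactification of this space by multi-scale differentials
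[BCGGM], [CMZ]. It is a nonsingular proper Deligne-Mumford stack, possibly
empty, and carries the class $\xi=c_1(\oh(1))$. (The opposite sign is used in
[CMZ].) If there is one component and no pole, $B$ maps birationally to a
stratum $\Hb_g(a)$ with $r=0$.

The {\em incidence graph} of $B$ has the components and the groups as vertices
and the poles as edges. Its connected components are the {\em pieces} of $B$.
A type with one piece is {\em linked}. The allowed residue vectors are the
$1$-cycles of this graph. If $h^1(B)$ is its first Betti number, period
coordinates give
\begin{equation}\label{dim}
\dim B=\sum_v(2g_v+n_v-1)+h^1(B)-1.
\end{equation}
The differential on one piece can be rescaled without changing the pointed
curve. Hence
\begin{equation}\label{van}
\text{if $B$ is not linked, every polynomial in the $\psi$ classes has integral $0$.}
\end{equation}

A {\em two-level graph} $L$ for $B$ is the dual graph of a degeneration, with
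the vertices divided into a nonempty top and a nonempty bottom. Each edge $e$
joins a zero of some index $\kappa_e$ on the top to a pole of the same index
on the bottom. The two levels are types $L^\top$ and $L^\perp$ with the
following groups. The groups of $L^\top$ are the nonempty intersections of the
groups of $B$ with the top. For each piece of $L^\top$, the edges leaving it
and the bottom poles of the groups which meet it together form one group of
$L^\perp$, if there are any. This is the global residue condition. The
remaining groups of $L^\perp$ are the groups of $B$ which do not meet the top.

Let $\delta_L$ be the class of the boundary divisor of $L$ multiplied by the
least common multiple of the $\kappa_e$. The divisor is empty exactly when one
of the levels is empty. We need three facts from [CMZ, Sections 4, 8, 9]. The
divisor relations go back to [S1].

\begin{enumerate}
\item[(i)] For a zero $p$ of index $a$,
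$$\xi+a\psi_p=\sum_{L:\ p\in L^\perp}\delta_L.$$
\item[(ii)] Let $\gamma^\top$ be a polynomial in $\xi$ and the $\psi$ classes
of the markings on the top, and $\gamma^\perp$ a polynomial in the $\psi$
classes of the markings on the bottom. Then
$$\int_B\delta_L\,\gamma^\top\gamma^\perp=\frac{\prod_e\kappa_e}{|\Aut L|}
\int_{L^\top}\gamma^\top\int_{L^\perp}\gamma^\perp.$$
\item[(iii)] Let $B$ be linked, and let $B^+$ be obtained by uniting two
distinct groups $R_1,R_2$. The residue sum over $R_1$ is a section of $\oh(1)$
which cuts out $B$ in the interior of $B^+$. Call $L$ {\em joined} if $R_1$
and $R_2$ meet the same piece of the top level, formed with the groups of $B$.
The section vanishes on the divisor of $L$ exactly when $L$ is not joined, and
$$[B]=\xi-\sum_{L\text{ not joined}}\delta_L\qquad\text{on }B^+.$$
\end{enumerate}

\subsection{Generating series}
Fix the indices $a_1,\ldots,a_n$, and work over the field $\Q(d_1,\ldots,d_n)$.
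Let $F$ be a power series in $t_1,t_2,\ldots$ with indeterminate coefficients,
and let $\mathcal R$ be the polynomial ring in these coefficients. For
$X\in\mathcal R[[t]]$, let $X[f]$ be the value of $X$ at $F=f$, and let
$X'[\alpha]$ be the derivative of $X$ with respect to $F$ in the direction of a
series $\alpha$. We view $X$ as a vector field: it defines the derivation
$\widehat X$ of $\mathcal R$ with $\widehat XF=X$. Then $\widehat XY=Y'[X]$.

For $S\subset\{1,\ldots,n\}$, an {\em $S$-type} is a type with distinguished
zeros $p_i$ of index $a_i$ for $i\in S$. The other zeros are {\em ordinary}.
Automorphisms fix the $p_i$ but may permute all the other data. Let
$D_b=b\,\partial/\partial t_b$. For a group $R$, let $D_R$ be the product of
the $D_b$ over the indices of its poles. Define
$$\wt(B)=\frac1{|\Aut B|}\prod_{\text{ordinary zeros}}t_{\text{index}}
\prod_{\text{groups }R}D_RF,\qquad
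\Psi_S=\prod_{i\in S}\frac1{1-d_i\psi_i}.$$
For $S\neq\emptyset$, let
$$V_S^\circ=\sum_{\text{linked $S$-types }B}\wt(B)\int_B\Psi_S .$$
Only finitely many types have a given set of zeros, so
$V^\circ_S\in\mathcal R[[t]]$. We set $V_S=V^\circ_S$ if $|S|\geq2$. For one
point, we add an unstable term:
$$V_i=V_{\{i\}}=V^\circ_{\{i\}}+U_i,\qquad
U_i=x_i\,\frac{\partial F}{\partial t_{a_i}}.$$

Two consequences of the Leibniz rule will be used repeatedly. Let
$X=\sum\wt(B)X(B)$ and $Y=\sum\wt(B)Y(B)$ be sums over linked types with
scalar coefficients. First,
\begin{equation}\label{leib}
Y'[X]=\sum_{B\text{ linked}}\wt(B)\sum_{L:\ L^\top\text{ linked}}
\frac{\prod_e\kappa_e}{|\Aut L|}\,X(L^\top)\,Y(L^\perp).
\end{equation}
To see this, note that $Y'[X]$ is formed by choosing a group $R$ of a type
$B_2$ and replacing $D_RF$ by $D_R\wt(B_1)$. Each factor $D_b$ of $D_R$ acts in
one of two ways. It may remove a variable $t_b$, which joins the pole to a zero
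of $B_1$ by an edge and contributes $\kappa_e=b$. Or it may act on a factor
$D_{R'}F$, which adds the pole to the group $R'$. These choices are exactly the
data of a linked type $B$ and a graph $L$ with levels $B_1$ and $B_2$. Second,
\begin{equation}\label{mark}
U_i'[X]-X'[U_i]=x_i\sum\wt(B)X(B),
\end{equation}
where the types on the right have an additional distinguished zero $p_i$.
Indeed, on the left the derivatives of the factors $D_RF$ cancel, and those of
the variables of the ordinary zeros remain. Both rules also apply if some
groups carry other series in place of $F$.

\subsection{The sum over orderings}
\begin{lm}\label{lie}
Summing over the orderings $(\sigma_1,\ldots,\sigma_m)$ of $S$, we have
$$\wV_S=\sum_\sigma\frac{\wV_{\sigma_1}\cdots\wV_{\sigma_m}}
{(x_{\sigma_2}-x_{\sigma_1})\cdots(x_{\sigma_m}-x_{\sigma_{m-1}})}.$$
\end{lm}

\bpf
For distinct $i,j\in S$,
$$(x_j-x_i)\Psi_S=x_j\Psi_{S\setminus j}-x_i\Psi_{S\setminus i}
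+(a_j\psi_j-a_i\psi_i)\Psi_S.$$
Integrate, and sum over the linked $S$-types. By (i), $a_j\psi_j-a_i\psi_i$ is
the sum of the $\delta_L$ with $p_i$ on top and $p_j$ on the bottom, minus the
sum with the roles reversed. By (ii), (\ref{van}), and (\ref{leib}), the last
term therefore contributes
$$\sum\Big((V_J^\circ)'[V_I^\circ]-(V_I^\circ)'[V_J^\circ]\Big),$$
summed over $S=I\sqcup J$ with $i\in I$ and $j\in J$. By (\ref{mark}), the
first two terms supply the commutators with $U_j$ and $U_i$. As
$\widehat U_i$ and $\widehat U_j$ commute, we find
$$(x_j-x_i)\wV_S=\sum\,[\wV_I,\wV_J].$$
Now use induction on $|S|$. A word $\wV_{\sigma_1}\cdots\wV_{\sigma_m}$ occurs
on the right once for each place between $i$ and $j$ at which it can be cut.
A cut after $\sigma_l$ removes the factor $x_{\sigma_{l+1}}-x_{\sigma_l}$ from
the denominator. Taken with the sign from the commutator, these factors add up
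to $x_j-x_i$.
\epf

We now include $\xi$. Let
$$H_S=\sum_B\wt(B)\int_B\frac{\Psi_S}{1-\xi},$$
summed over the $S$-types with one component and no poles. This is a series in
$t$ which does not involve $F$. If $r=0$, the constant term of
$H_{\{1,\ldots,n\}}$ is $I_g(a)$. Introduce commuting variables $\epsilon_i$
with $\epsilon_i^2=0$. Let $\epsilon_S=\prod_{i\in S}\epsilon_i$ and
$H=\sum_S\epsilon_SH_S$.

\begin{pr}\label{order}
For $\varphi\in\mathcal R$ and $S\neq\emptyset$,
$$[\epsilon_S]\,\varphi[H]=\sum_\sigma
\frac{(\wV_{\sigma_1}\cdots\wV_{\sigma_m}\varphi)[H_\emptyset]}
{(1+x_{\sigma_1})(x_{\sigma_2}-x_{\sigma_1})\cdots(x_{\sigma_m}-x_{\sigma_{m-1}})}.$$
\end{pr}

\bpf
For $j\in S$,
\begin{equation}\label{xiid}
(1+x_j)\frac{\Psi_S}{1-\xi}=x_j\frac{\Psi_{S\setminus j}}{1-\xi}+\Psi_S
+(\xi+a_j\psi_j)\frac{\Psi_S}{1-\xi}.
\end{equation}
Apply (i) and (ii) to the last term. The top level has no poles, so it is
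birational to the projectivization of a product of cones, one for each top
vertex. As Segre classes are multiplicative, its integral is the product of the
integrals of the top vertices. The bottom level is linked and has one group for
each top vertex. Summing over the types, we obtain
$$(1+x_j)\,\epsilon_j\frac{\partial H}{\partial\epsilon_j}
=\sum_{J\ni j}\epsilon_JV_J[H].$$
The three terms of (\ref{xiid}) account for $U_j$, the types without groups,
and the types with groups respectively. By the chain rule,
$$(1+x_j)\,[\epsilon_S]\,\varphi[H]
=\sum_{j\in J\subset S}[\epsilon_{S\setminus J}]\,(\wV_J\varphi)[H].$$
Use induction and Lemma \ref{lie}. A word now occurs once for each cut before
$j$, including the cut at its beginning. The factors removed from the
denominator add up to $1+x_j$.
\epf

\section{\bf{Relations via residues}}

In this section there is one distinguished zero $p$. We write
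$a,d,x,\Psi,U,V^\circ,V$ for the associated data. Our aim is to calculate $V$.

\subsection{Chains}
Let $\alpha,\beta$ be series in $t$. A {\em marked type} is a linked type $B$
with an ordered pair of distinct groups $R_1,R_2$. In its weight we use
$D_{R_1}\alpha$ and $D_{R_2}\beta$ in place of $D_{R_1}F$ and $D_{R_2}F$.
Define a bilinear expression, depending on $F$, by
$$\C(\alpha,\beta)=\sum_B\wt(B)\int_{B^+}1,$$
summed over the marked types with no distinguished zero.

Let $h_b=D_bF$. Define $\rho_m$ by
\begin{equation}\label{rho}
\sum_{m\geq0}\rho_mw^{-m}=\Big(1-\sum_{b\geq1}b\,h_bw^{-b-1}\Big)^{-1},
\end{equation}
with $\rho_m=0$ for $m<0$. Define two symmetric matrices, indexed by
$b,c\geq1$, by
$$A_{bc}=\sum_mt_m\,\rho_{m-b-c-1},\qquad N_{bc}=D_bD_cF.$$
We give $t_m$ degree $m$. All terms of $A_{bc}$ have degree greater than $b+c$,
so the matrix products below converge.

\begin{lm}\label{chain}
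$\ \C(\alpha,\beta)=\sum_{b,c}D_b\alpha\cdot\big(A(1-NA)^{-1}\big)_{bc}\cdot D_c\beta$.
\end{lm}

\bpf
Suppose $B^+$ is nonempty of dimension $0$. As $h^1(B^+)=h^1(B)+1$,
formula (\ref{dim}) shows that every component is rational with one zero, and
that the incidence graph of $B$ is a tree. The residues are then supported on
the path from $R_1$ to $R_2$.

No component can have all its residues equal to $0$. Otherwise, if its poles
have indices $b_1,\ldots,b_s$, a primitive of the differential has degree
$\sum b_l$ and local degree $\sum b_l+s-1$ at the zero. This forces $s=1$,
contradicting stability. So the path passes through every component. The groups
in the interior of the path have two poles each, and all other groups have one.

Consider a rational component with one zero, two poles with unconstrained
residues, and $s$ labelled residueless poles of indices $b_1,\ldots,b_s$. Up to
scale, there are
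$$s!\,b_1\cdots b_s$$
such differentials, see [BR] and also [GT]. If the zero has index $m$ and the
two poles have indices $b,c$, then $\sum(b_l+1)=m-b-c-1$. The sum over the
residueless poles and the zero therefore gives $A_{bc}$. The residue conditions
along the path fix the relative scales of the components uniquely, and each
interior group contributes $N$. The sum over the length of the path is
$A+ANA+\cdots$.
\epf

\subsection{A second order equation}
For a vector field $X$, let
$$(\cL_X\C)(\alpha,\beta)=\C'[X](\alpha,\beta)+\C(X'[\alpha],\beta)
+\C(\alpha,X'[\beta])-X'[\C(\alpha,\beta)].$$
In the first term, $\C$ is differentiated with respect to $F$ while
$\alpha,\beta$ are fixed.

\begin{pr}\label{second}
$$V''[\alpha,\beta]+(\cL_V\C)(\alpha,\beta)
=-x\,\big(V'[\alpha\beta]-\alpha V'[\beta]-\beta V'[\alpha]\big).$$
\end{pr}

\bpf
Summing over the marked types with distinguished zero $p$, we have
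\begin{align}
V''[\alpha,\beta]&=\sum\wt(B)\int_B\Psi,\label{vv}\\
V'[\alpha\beta]-\alpha V'[\beta]-\beta V'[\alpha]&=\sum\wt(B)\int_{B^+}\Psi.\label{vm}
\end{align}
The term $U$ contributes to neither left side, and (\ref{vv}) is clear. For
(\ref{vm}), expand $D_R(\alpha\beta)$ as a sum over $R=R_1\sqcup R_2$. The terms
with $R_1$ or $R_2$ empty are those subtracted on the left. If splitting $R$
gives a type which is not linked, then $h^1$ is unchanged, so the space is
unchanged and its integral vanishes by (\ref{van}). The remaining terms
correspond to marked types.

By (i) and (iii), the following relation holds on $B^+$:
\begin{equation}\label{resrel}
[B]=-a\psi_p+\sum_{\substack{p\in L^\perp\\ L\text{ joined}}}\delta_L
-\sum_{\substack{p\in L^\top\\ L\text{ not joined}}}\delta_L.
\end{equation}
Multiply by $\wt(B)\Psi$, integrate, and sum over $B$. The left side gives
(\ref{vv}). We consider the three terms on the right in turn.

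Since $a\psi_p\Psi=x(\Psi-1)$, the first term gives $-x$ times (\ref{vm}),
plus $x\sum\wt(B)\int_{B^+}1$. The latter equals $-\cL_U\C$ by (\ref{mark}).

In the second term, the integrand on the top is $1$. By (\ref{van}), the top
must be linked as a level of $B^+$. Since $L$ is joined, it is then also linked
as a level of $B$. So the top is a marked type with its two groups united. By
(\ref{leib}), these graphs give $(V^\circ)'[\C(\alpha,\beta)]$.

In the third term, uniting $R_1$ and $R_2$ creates no cycle on the top. The top
space is therefore the same for $B$ and $B^+$. By (\ref{van}), it must be linked
as a level of $B$, so it meets at most one of $R_1,R_2$. The bottom is then a
marked type with its two groups united, and its integrand is $1$. According as
the top meets $R_1$, meets $R_2$, or meets neither, (\ref{leib}) gives
$$-\C((V^\circ)'[\alpha],\beta),\qquad-\C(\alpha,(V^\circ)'[\beta]),\qquad
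-\C'[V^\circ](\alpha,\beta).$$
The boundary terms add up to $-\cL_{V^\circ}\C$, and $V=V^\circ+U$.
\epf

\subsection{A Legendre transformation}
We now remove $\C$ by a change of coordinates. For any $h=(h_1,h_2,\ldots)$, let
$w(u)=u+O(u^{-1})$ be the inverse of
$$u=w+\sum_{b\geq1}h_bw^{-b}.$$
Let $Q_m$ be the sum of the terms of positive degree in $w(u)^m/m$. This will
agree with the notation of the Introduction for the values of $h$ found in
Section 3.1. The derivative $w_u$ is the series (\ref{rho}), and
$\partial w/\partial h_b=-w^{-b}w_u$. Hence
\begin{equation}\label{dq}
\frac{\partial Q_m}{\partial h_b}=-\sum_{c\geq1}c\,\rho_{m-b-c-1}\,Q_c.
\end{equation}
Take $h_b=D_bF(t)$. Define new variables $T_1,T_2,\ldots$ and a series $P(T)$ by
\begin{align}
T(u)&=\sum_{m\geq1}T_m\frac{u^m}m=\sum_{m\geq1}t_mQ_m(u),\label{tt}\\
P(T)&=F(t)-\sum_{m\geq1}\frac{t_mh_m}m-[u^{-1}]\,T(u)\log\frac{w(u)}u.\label{pp}
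\end{align}
The difference $T_m-t_m$ has only terms of degree greater than $m$, so the
substitution (\ref{tt}) is invertible. For a series $\alpha(t)$, define $\ta$ by
$\ta(T)=\alpha(t)$.

\begin{lm}\label{leg}
The map $F\mapsto P$ preserves the constant term and is an invertible polynomial
change of coordinates. Its inverse $\Phi$ satisfies
$$\Phi'[\ta]=\alpha,\qquad\Phi''[\ta,\tb]=-\C(\alpha,\beta).$$
\end{lm}

\bpf
The right side of (\ref{pp}) has the form $F(t)+\sum t_mc_m(h)$, in which $h_m$
cancels from $c_m$. So $c_m$ and $Q_m$ involve only the $h_b$ with $b<m$. It
follows that each coefficient of $P$ is the same coefficient of $F$ plus a
polynomial in coefficients of lower degree. This proves the first assertion.

Regard the right side of (\ref{pp}) as a function of independent variables
$t,h,T$. Its derivative in $t_m$ vanishes when $h_m=D_mF$. Its derivative in
$h_b$ is
$$-\frac{t_b}b+[u^{-1}]\,T(u)\,w^{-b-1}w_u.$$
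This vanishes under (\ref{tt}), because
$$[u^{-1}]\,Q_mw^{-b-1}w_u=\frac1m\,[u^{-1}]\,w^{m-b-1}w_u=\frac{\delta_{mb}}m.$$
A variation $\alpha$ of $F$ therefore changes $P(T)$ by $\alpha(t)$. Hence
$\Phi'[\ta]=\alpha$.

Now fix $\tb$. Let $v_c$ be the derivative of $\tb(T)$ in the direction $cQ_c$.
By (\ref{dq}),
$$\sum_mt_m\frac{\partial Q_m}{\partial h_b}=-\sum_cA_{bc}\,cQ_c.$$
The chain rule gives $D_b\beta=((1-NA)v)_b$. It also shows that a variation
$\alpha$ of $F$ changes $\beta(t)=\tb(T(t))$ by
$-\sum D_b\alpha\,A_{bc}\,v_c$. This is $-\C(\alpha,\beta)$ by
Lemma \ref{chain}.
\epf

Let $W$ be the vector field $V$ in the coordinates $P$, so that
$$W[P](T)=V[F](t).$$
Differentiating $V=\Phi'[W]$ once and twice, we obtain
\begin{equation}\label{wone}
\Phi'[W'[\ta]]=V'[\alpha]+\C(\alpha,V),
\end{equation}
\begin{align*}
V''[\alpha,\beta]-V'[\C(\alpha,\beta)]=\ &\Phi'[W''[\ta,\tb]]+\Phi''[W'[\ta],\tb]\\
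&+\Phi''[\ta,W'[\tb]]+\Phi'''[\ta,\tb,W].
\end{align*}
The derivative of the formula for $\Phi''$ in the direction $W$ is
$$\Phi'''[\ta,\tb,W]=-\C'[V](\alpha,\beta)+\C(\C(\alpha,V),\beta)+\C(\alpha,\C(\beta,V)).$$
Together, these equations give $\Phi'[W'']=V''+\cL_V\C$. As $\Phi'$ is a ring
homomorphism, Proposition \ref{second} becomes
\begin{equation}\label{flat}
W''[\alpha,\beta]=-x\,\big(W'[\alpha\beta]-\alpha W'[\beta]-\beta W'[\alpha]\big)
\end{equation}
for all series $\alpha,\beta$ in $T$.

\subsection{The solution}
The initial conditions come from the twisted double ramification cycle
$\DR_g(c)$ on $\Mb_{g,m}$, where $c_1,\ldots,c_m$ are nonzero integers with sum
$2g-2+m>0$. We use three known results.

\begin{enumerate}
\item[(a)] By [CSS, Theorem 1.1],
$$\int_{\DR_g(c)}\psi_1^{2g-3+m}=[z^{2g}]\,
\exp\Big(\frac{c_1z\,\cS'(z)}{\cS(z)}\Big)\frac{\prod_{i>1}\cS(c_iz)}{\cS(z)^{2g+m}}.$$
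\item[(b)] If all $c_i>0$, this number is $-c_1\int_{\Hb_g(c)}\psi_1^{2g-2+m}$
[CSS, Section 1.2].
\item[(c)] If some $c_i<0$, regard an entry $-b<0$ as a pole of index $b$. Then
$\DR_g(c)$ is a sum over star graphs, weighted by $\prod_e\kappa_e/|\Aut|$, of
products of closures of strata. The central vertex carries all the poles,
including a pole of index $\kappa_e$ for each edge, and has no residue
conditions. The outer vertices carry holomorphic strata. This was conjectured in
[FaP] and proven in [HS] and [BHPSS].
\end{enumerate}

Define
$$Z(u)=\exp\Big(x\int_{u-d/2}^{u+d/2}\log y\ \dd y\Big)=u^a\big(1+O(u^{-2})\big).$$
Let $s=(s_1,s_2,\ldots)$, where $s_b=-\Delta(u^{-b})=O(u^{-b-1})$.

\begin{pr}\label{vertex}
$$W[P](T)=-\frac1{ad}\,[u^{-1}]\ Z(u)\,
\exp\Big(\Delta T(u)-x\big(P(T+s)-P(T)\big)\Big).$$
\end{pr}

\bpf
Each coefficient of the right side is a polynomial in the coefficients of $P$.
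Differentiation in the direction $\alpha$ inserts the factor
$-x(\alpha(T+s)-\alpha(T))$, so the right side satisfies (\ref{flat}). For
$l\geq2$, equation (\ref{flat}) determines the part of $W$ of polynomial degree
$l$ in $P$ from the part of degree $l-1$. It suffices to compare the values and
the first derivatives at $P=0$, where $F=0$ and $T=t$.

Make the substitution $u\pm d/2=d\,e^{\pm z/2}/(z\cS(z))$. Then
$$Z=\Big(\frac d{z\cS}\Big)^ae^{az\cS'/\cS},\qquad
\Delta\frac{u^c}c=\Big(\frac d{z\cS}\Big)^cz\,\cS(cz),\qquad
\frac{\dd u}{\dd z}=-\frac d{(z\cS)^2}.$$
With $c_1=a$, formula (a) takes the form
\begin{equation}\label{dru}
\int_{\DR_g(c)}\Psi=\frac1{d^2}\,[u^{-1}]\ Z(u)\prod_{i>1}\Delta\frac{u^{c_i}}{c_i}.
\end{equation}
By parity and degree, the right side vanishes if $c$ does not correspond to an
integer $g\geq0$. It equals $1/d$ in the unstable case $c=(a,-a)$.

The value $V[0]$ is a sum over connected holomorphic strata. By (b) and
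(\ref{dru}), it equals $-\frac1{ad}[u^{-1}]Ze^{\Delta T}$, as required.

By (\ref{wone}) and Lemma \ref{chain}, the first derivative at $0$ is
\begin{equation}\label{init}
W'[\alpha]=(V^\circ)'[\alpha]+\sum_{b,c}t_{b+c+1}\,D_b\alpha\,D_cV[0]+\frac1dD_a\alpha.
\end{equation}
The first term is a sum over types with one group. The residue condition is
then automatic, so types with several components contribute $0$ by rescaling.
What remains is the contribution of the one-vertex graphs in (c).

Every outer vertex in (c) has positive dimension. So a further star graph
contributes to $\int\Psi$ only if it has a single outer vertex, this vertex
contains $p$, and the central stratum has dimension $0$. The central vertex is
then rational with three special points: a marked pole of index $b$, an edge of
index $c$, and a zero of index $b+c+1$. These graphs give the second term of
(\ref{init}). The third term is the unstable case of (\ref{dru}). Summing
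(\ref{dru}) over all zeros and all nonempty sets of poles, we find
$$W'[\alpha]=\frac1{d^2}\,[u^{-1}]\ Z\,e^{\Delta T}\big(\alpha(T+s)-\alpha(T)\big).$$
This is the required derivative, since $x/(ad)=1/d^2$.
\epf

\section{\bf{The Gamma function and Theorems 1-2}}

\subsection{The series $H_\emptyset$}
On $\PE$ we have $\sum_j\lambda_j\xi^{g-j}=0$. Together with
$c(\hodge)c(\hodge^*)=1$, this implies $\xi^{2g}=0$. A holomorphic stratum with
$m$ zeros has dimension $2g-2+m$, so only $m=1$ contributes to $H_\emptyset$.
Hence
$$H_\emptyset=\sum_b\frac{h_bt_b}b$$
for rational numbers $h_b$ which vanish when $b$ is even. Let $w$ and $Q_m$ be
the series of Section 2.3 for these values. The transform of $H_\emptyset$ is
the linear function
$$P_0(T)=-[y^{-1}]\,T(y)\log\frac{w(y)}y.$$
A termwise comparison shows
$P_0(s)=-\int_{u-d/2}^{u+d/2}\log(w(y)/y)\,\dd y$. Therefore
\begin{equation}\label{gdef}
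Z(u)\,e^{-xP_0(s)}=G(u)^a,\qquad
G(u)=\exp\Big(\frac1d\int_{u-d/2}^{u+d/2}\log w(y)\,\dd y\Big).
\end{equation}
Propositions \ref{order} and \ref{vertex}, for one distinguished zero of index
$a$, now give
\begin{equation}\label{hone}
H_{\{1\}}=-\frac1{a(a+d)}\,[u^{-1}]\ G(u)^a\exp\Big(\sum_mt_m\Delta Q_m(u)\Big).
\end{equation}

\begin{lm}\label{gamma}
We have $w=G_0$ and $G=G_d$.
\end{lm}

\bpf
For odd $a$, the constant term of (\ref{hone}) is an integral over a minimal
stratum, so it is a polynomial in $d$. Hence $[u^{-1}]G^a=0$ at $d=-a$. The
coefficient $[u^{-1}]G^a$ is $-ah_a$ plus a polynomial in $d$ and the $h_b$ with
$b<a$. These conditions therefore determine the odd series $w$ uniquely.

The series $G_0$ is odd, and $\log G_0(y)$ is the expansion of
$(\log\Gamma)'(y+\frac12)$. For $w=G_0$, formula (\ref{gdef}) thus gives
$G=G_d$. Finally,
$$G_{-a}(u)^a=\prod_{j\in\mathbb Z,\ |j|<a/2}(u+j)$$
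is a polynomial, so the conditions are satisfied.
\epf

\subsection{Proof of Theorem 2}
Apply Proposition \ref{order} to $S=\{1,\ldots,n\}$ and to the constant term
$\varphi=F(0)=P(0)$. By symmetry, it suffices to treat the ordering
$(1,\ldots,n)$. Define
$$P_m=P_{m-1}+\epsilon_mW_m[P_{m-1}]\quad(1\leq m\leq n),\qquad
P_n=P_0+\sum_{S\neq\emptyset}\epsilon_SP_S.$$
Since $\epsilon_m^2=0$, the numerator $(\wV_1\cdots\wV_n\varphi)[H_\emptyset]$ is
the constant term of $P_{\{1,\ldots,n\}}$.

Let $\Delta_m$ and $s^{(m)}$ denote $\Delta$ and $s$ in the variables $u_m,d_m$.
If $m$ is the largest element of $S$, then Proposition \ref{vertex} and
(\ref{gdef}) give
$$P_S=\frac{-1}{a_md_m}[u_m^{-1}]\,G_{d_m}(u_m)^{a_m}e^{\Delta_mT}
\sum_\pi\prod_{J\in\pi}(-x_m)\big(P_J(T+s^{(m)})-P_J(T)\big).$$
The sum is over the set partitions $\pi$ of $S\setminus m$. By induction, $P_J$
is an iterated coefficient of an expression in which $T$ occurs only through
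the factor $\prod_{j\in J}e^{\Delta_jT}$. As
$$\sum_bs^{(m)}_b\frac{u_j^b}b=\Delta_m\log\Big(1-\frac{u_j}{u_m}\Big),$$
the shift by $s^{(m)}$ multiplies $e^{\Delta_jT}$ by
$$\exp\Big(\Delta_j\Delta_m\log\Big(1-\frac{u_j}{u_m}\Big)\Big)=K_{jm}.$$
Each block $J$ thus contributes the factor
$-x_m(\prod_{j\in J}K_{jm}-1)$. Setting $\tau(\max J)=m$ identifies the nested
partitions with the trees $\tau$. There are $n$ signs from the vertices and
$n-1$ from the edges, so the total sign is $-1$. This proves
Theorem \ref{main}. \qed

\subsection{Proof of Theorem 1}
For $r=0$, the theorem is (\ref{hone}) together with Lemma \ref{gamma}. The
unmarked zeros are handled by the following formula.

\begin{lm}\label{forget}
Summing over $s\in\mathbb Z_{\geq0}^n$ with $|s|=\sum s_i\leq r$, we have
$$I_g(a)=\sum_s\frac1{(r-|s|)!}\prod_{i=1}^n\frac{(-d_i)^{s_i}}{s_i!}\cdot
I_g(a+s,\underbrace{2,\ldots,2}_{r-|s|}),$$
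where the variables $d_i$ of the new markings are set to $0$.
\end{lm}

\bpf
Let $r>0$, let $X=\Hb_g(a,2)$, and let $\pi$ forget the last marking $q$. Then
$\pi_*[X]=r[\Hb_g(a)]$. Let $E_i$ be the divisor of curves with a rational tail
carrying just $p_i$ and $q$. The comparison of cotangent lines gives
$$\Psi_{\{1,\ldots,n\}}=\pi^*\Psi_{\{1,\ldots,n\}}\cdot\Big(1+\sum_id_iE_i\Big).$$
We claim $\pi_*(E_i\cap[X])=[\Hb_g(a+e_i)]$, where $e_i$ is the $i^{th}$ unit
vector.

Mark the other $r-1$ simple zeros, and pull $E_i$ back to the space of
multi-scale differentials. A horizontal node of a holomorphic differential is
nonseparating, and top vertices have positive genus. So the pull-back is
supported on two-level graphs in which $p_i$ and $q$ lie on a rational bottom
vertex with one edge. If there is another bottom vertex, the differential on the
rational vertex can be rescaled, and the divisor is contracted in $\PE$. If the
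rational vertex carries another simple zero, its moduli are forgotten, and the
divisor is again contracted. Only one graph remains. It has a single edge, so
its divisor occurs with multiplicity $1$ and has degree $1$ over its top level.
After division by $(r-1)!$, this proves the claim.

We conclude
$$r\,I_g(a)=I_g(a,2)-\sum_id_i\,I_g(a+e_i),$$
and the lemma follows by induction on $r$.
\epf

Since $\Delta Q_2=d\cdot u$, Theorem \ref{one} follows from the case $r=0$ and
Lemma \ref{forget}. \qed

\subsection{The formula of Faber and Pandharipande}
Let $\nu(c)=[u^{-2g}](G_d(u)/u)^c$. This is a polynomial in $c$ of degree at
most $g$, and $\nu(0)=0$. Theorem \ref{one} for $a=(1)$ reads
$$I_g(1)=d^{2g-2}\sum_{c=0}^{2g-1}\frac{(-1)^c\,\nu(c)}{c!\,(2g-1-c)!\,(c+d)}
=\frac{d^{2g-2}\,\nu(-d)}{d(d+1)\cdots(d+2g-1)}.$$
The second equality is Lagrange interpolation in $c$. For $d>0$, the Beta
integral gives
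$$\frac{\Gamma(u+\frac{1-d}2)}{\Gamma(u+\frac{1+d}2)}
=\frac1{\Gamma(d)}\int_0^\infty e^{-uz}\,z^{d-1}\cS(z)^{d-1}\,\dd z.$$
Expanding for large $u$, we find
$$\nu(-d)=d(d+1)\cdots(d+2g-1)\,[z^{2g}]\,\cS(z)^{d-1}.$$
This recovers (\ref{fpp}).

\section{\bf{Connected components and Theorems 3-4}}

\subsection{Proof of Theorem 3}
Allow only odd indices, and use only the variables $t_m$ with $m$ odd. Count
each connected component of a space $B$ with the sign given by the total parity
of its theta characteristics. The relations (i) and (iii) hold on each
connected component. By [W, Proposition 1.1], the parity along the divisor of
$L$ is the sum of the parities of the vertices if all $\kappa_e$ are odd. If
some $\kappa_e$ is even, half of the prong-matchings have each parity. So (ii)
holds with signs in the first case, and $L$ contributes $0$ in the second.

Rational components are even, so Lemma \ref{chain} is unchanged. The series $w$
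and $Q_m$ are odd, so only the $T_m$ with $m$ odd occur. Hence
Proposition \ref{order} and equations (\ref{wone}) and (\ref{flat}) hold for the
signed series.

Statements (a), (b), (c) also hold with signs. The right side of (a) acquires
the factor $2^{-g}\cosh(z/2)$ inside the coefficient, and only odd $\kappa_e$
occur in (c). These statements are conditional in [CSS, Assumption 1.3 and
Theorem 1.4]. The spin double ramification formula on which they rest is proven
in [HPS].

Adjoin $\sqrt2$, and put $d'=d/\sqrt2$. Let $Z'$, $\Delta'$, $s'$ be defined with
$d'$ in place of $d$, keeping only the $s'_b$ with $b$ odd. Under the
substitution of Section 2.4 for $d'$, the function $\cosh(z/2)$ becomes
$\chi(u)=u/\sqrt{u^2-d'^2/4}$. The signed form of (\ref{dru}) is
$$\frac1{d^2}\,[u^{-1}]\ \chi\,Z'\prod_{i>1}\sqrt2\,\Delta'\frac{u^{c_i}}{c_i}.$$
The proof of Proposition \ref{vertex} then gives
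$$W[P]=-\frac1{ad}\,[u^{-1}]\ \chi\,Z'\,
\exp\Big(\sqrt2\,\Delta'T-x\big(P(T+\sqrt2\,s')-P(T)\big)\Big).$$

Repeat Sections 3.1 and 3.2, and then replace each $u_i$ by $u_i/\sqrt2$. This
restores the step $d_i$. The factor $G^a$ becomes
\begin{equation}\label{sping}
2^{-(a+1)/2}\,\frac u{\sqrt{u^2-d^2/4}}\,
\exp\Big(\frac ad\int_{u-d/2}^{u+d/2}\log\tilde w(y)\,\dd y\Big),
\end{equation}
where $\tilde w(y)=\sqrt2\,w(y/\sqrt2)$. The factor $K_{jm}$ becomes
$$\exp\Big(-2\Delta_j\Delta_m\sum_{b\text{ odd}}\frac{(u_j/u_m)^b}b\Big)
=k_{jm}(u_m-u_j)\,k_{jm}(u_m+u_j).$$

As in Lemma \ref{gamma}, $\tilde w$ is the unique odd series $y+O(y^{-1})$ for
which (\ref{sping}) has no $u^{-1}$ term at $d=-a$, for every odd $a$. The odd
series
$$\tilde w(y)=\big(G_0(y-\tfrac12)\,G_0(y+\tfrac12)\big)^{1/2}$$
has this property. Indeed, (\ref{sping}) at $d=-a$ is then a constant multiple
of the polynomial $u\prod(u+j)$, where $j$ runs over the elements of
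$\mathbb Z+\frac12$ with $|j|<a/2$. Finally, $\sum_i(a_i+1)/2=g+n-1$. This proves
Theorem \ref{spin}. \qed

\subsection{Proof of Theorem 4}
Apply (\ref{xiid}) with $S=\{1\}$ on the hyperelliptic component of the space of
multi-scale differentials. As in Section 3.1, a top vertex contributes only if
it has exactly one zero. So in a contributing graph $L$, the top consists of $s$
unmarked tails attached to a single bottom vertex, of some genus $l$.

A point with graph $L$ lies on the hyperelliptic component exactly when the
following condition holds: the tails are hyperelliptic, and the bottom has an
involution with rational quotient which fixes the nodes and either fixes $p_1$
(for $Y_g$) or exchanges $p_1,p_2$ (for $Y'_g$). The condition is necessary,
since the limit of the hyperelliptic involution cannot exchange tails of positive
genus. Conversely, such a curve underlies an admissible double cover, so it is a
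limit of pointed curves of the component. The multi-scale differentials over it
form a connected set. Those with graph $L$ are parametrized by the choice of a
nonzero smoothing direction at each node, and the others are their limits. As
the ambient stack is nonsingular, all of them lie on the hyperelliptic component.

The bottom integrals are calculated on the spaces of branch points, as in
[FP, Section 3.2]. The components of an admissible cover which carry the $p_i$
remain stable when the unmarked ramification points are forgotten. For $Y_g$,
we have $l\geq1$, and the bottom locus has degree $\frac12$ over
$[\Mb_{0,2l+2}/S_{2l+1-s}]$. The class $\psi_1$ is half of the cotangent class at
the image of $p_1$. For $Y'_g$, we have $l\geq0$, and the bottom locus has degree
$1$ over $[\Mb_{0,2l+3}/S_{2l+2-s}]$. Both $\psi_1$ and $\psi_2$ equal the
cotangent class at the common image of $p_1,p_2$. The case $s=0$ proves the last
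assertion of the theorem. In the two cases, we obtain
$$\int\psi_1^{2l-1}=\frac1{4^l\,(2l+1-s)!},\qquad
\int\psi_1^{2l}=\frac1{(2l+2-s)!}.$$

Let $J_g$ and $J'_g$ be the two integrals of the theorem, and let
$$\theta(z)=z+\sum_{g\geq1}(2g-1)\,z^{2g+1}\int_{Y_g}\xi^{2g-1}.$$
Summing over $l$ and over the tails by (ii), we find
\begin{align*}
(d+2g-1)\,J_g&=[z^{2g+1}]\ \frac2d\sinh\frac{d\,\theta(z)}2,\\
(d+g)\,J'_g&=[z^{2g+2}]\ \frac1d\cosh\big(d\,\theta(z)\big).
\end{align*}
In the first line, the term linear in $\theta$ comes from the first term of
(\ref{xiid}). The right side of that line must vanish at $d=1-2g$, and these
conditions determine $\theta$ recursively. Now use the classical expansions
\begin{align*}
\frac2d\sinh\Big(d\operatorname{arcsinh}\frac z2\Big)
&=\sum_{g\geq0}\frac{\prod_{j=1}^g(d^2-(2j-1)^2)}{4^g\,(2g+1)!}\,z^{2g+1},\\
\cosh\Big(2d\operatorname{arcsinh}\frac z2\Big)
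&=\sum_{m\geq0}\frac{\prod_{j=0}^{m-1}(d^2-j^2)}{(2m)!}\,z^{2m}.
\end{align*}
The first shows that $\theta=2\operatorname{arcsinh}(z/2)$. Both formulas of
Theorem \ref{hyp} follow. \qed

\end{document}
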